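# When does a Gauss–Markov process in Hilbert space have continuous paths?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ solve $dX=AX\,dt+B\,dW$ in a Hilbert space, where $W$ is a cylindrical Wiener process. We show that $X$ can exist and yet be unbounded on every time interval, even for $B=I$. For bounded $B$, the condition
$$\int_0^1\|e^{tA}B\|_{HS}^2\,(\log^*\tfrac1t)^\alpha\,dt<\infty$$
implies path continuity for all semigroups if and only if $\alpha\ge1$. Here $\log^*$ is the inverse of the tower function. For contraction semigroups and analytic semigroups we give necessary and sufficient conditions for continuity, allowing unbounded noise operators. In these two classes, a solution with bounded $B$ is continuous whenever it exists.

## 1. The problem and the results

Let $H,U$ be real separable Hilbert spaces, $S$ a $C_0$-semigroup on $H$ with generator $A$, and $W$ a cylindrical Wiener process on $U$. Write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. A *kernel* is a family of Hilbert–Schmidt operators $\Phi(t):U\to H$, $t>0$, such that
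$$\Phi(t+s)=S(t)\Phi(s),\qquad \int_0^1\|\Phi(t)\|_2^2\,dt<\infty .$$
We study the process and its covariance
$$X(t)=\int_0^t\Phi(t-s)\,dW(s),\qquad Q_t=\int_0^t\Phi(s)\Phi(s)^*\,ds .$$
We call $X$ *continuous* if it has a modification with continuous paths in $H$.

The main example is $\Phi(t)=S(t)B$ with $B$ bounded. Then $X$ solves $dX=AX\,dt+B\,dW$, and square integrability of $\Phi$ is exactly the condition for a solution to exist.

General kernels also cover boundary noise. Goldys, Peszat and Zabczyk [9] showed that every time-homogeneous Gauss–Markov family on $H$ satisfying their weak continuity and nondegeneracy hypothesis is such a process plus a continuous mean. Their theorem does not say which of these processes have continuous paths.

### Previous results

* Da Prato, Kwapień and Zabczyk [5] (see also [6, Chapter 5]) proved by factorization that $X$ is continuous if
$$\int_0^1t^{-\gamma}\|S(t)B\|_2^2\,dt<\infty\quad\text{for some }\gamma>0. \tag{1.1}$$
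This is the standard condition for general semigroups. Further sufficient conditions are in [13].
* For self-adjoint $A$ and noise diagonal in the same basis, Iscoe, Marcus, McDonald, Talagrand and Zinn [10] found a nearly sharp criterion, and Fernique [8] an exact one. The discontinuous diagonal examples need unbounded $B$.
* Kotelenez [11] proved continuity for contraction semigroups when the driving martingale takes values in $H$. For our equation this means that $B$ is Hilbert–Schmidt.
* Brzeźniak, Peszat and Zabczyk [4] found unbounded scalar convolutions with continuous kernels. In the associated Banach space equation, these give nonexistence rather than discontinuous solutions [7].
* Veraar and van Winden [16] recently constructed unbounded convolutions with a scalar Brownian motion and a random integrand in $L^2(0,1;H)$. They also proved that deterministic integrands of that class always give continuous paths. Neither result covers additive cylindrical noise.

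To my knowledge, it has remained open since [5] whether the weight in (1.1) can be dropped, even for $B=I$ or for contraction semigroups.

### New results

Put $N_0=1$, $N_{j+1}=2^{N_j}$ and $\log^*x=\min\{j\ge 0:N_j\ge x\}$.

**Theorem 1 (existence does not imply continuity).** For every $\alpha\in[0,1)$ there are a bounded $C_0$-semigroup $S$ on a Hilbert space $H$ and a vector $y\in H$ with the following properties. First,
$$\int_0^1\|S(t)\|_2^2\,(\log^*\tfrac1t)^\alpha\,dt<\infty .$$
Second, if $X$ is any modification of the solution of $dX=AX\,dt+dW$, $X(0)=0$, then almost surely $\langle X(\cdot),y\rangle$ is unbounded on every nondegenerate interval.

**Theorem 2 (the sharp general condition).** For every $C_0$-semigroup $S$ there is $\alpha<1$ with the following property. If $\Phi$ is a kernel such that $\|Q_t\|=O(t^\gamma)$ as $t\downarrow0$ for some $\gamma>0$, and
$$\int_0^1\|\Phi(t)\|_2^2\,(\log^*\tfrac1t)^\alpha\,dt<\infty,$$
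then $X$ is continuous.

For bounded $B$ we always have $\|Q_t\|=O(t)$. Thus the weight $t^{-\gamma}$ in (1.1) can be replaced by $\log^*(1/t)$, and no smaller power of $\log^*(1/t)$ works for all semigroups.

Write $\|X\|_\infty=\sup_{t\in[0,1]\cap\mathbb Q}|X(t)|$, and use the same notation for real processes.

**Theorem 3 (exact criteria).** For an arbitrary kernel, consider the following statements.

* (a) $X$ is continuous.
* (b) For every $y\in H$, $\|\langle X,y\rangle\|_\infty<\infty$ almost surely.
* (c) For every $y\in H$, $\displaystyle\int_0^{1/2}\frac{\langle Q_ty,y\rangle^{1/2}}{t\sqrt{\log(1/t)}}\,dt<\infty$.
* (d) $\displaystyle\int_0^1\|Q_t\|\,\frac{dt}t<\infty$.

Then:

1. For every semigroup, (a)⇒(b)⇒(c)⇒(d).
2. If $\|S(t)\|\le e^{\omega t}$ for some $\omega$ in some equivalent Hilbert norm, all four statements are equivalent. If $\|S(t)\|\le1$, then, with absolute constants,
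$$\mathbb E\|X\|_\infty^2\asymp \operatorname{Tr}Q_1+\int_0^1\|Q_t\|\,\frac{dt}t. \tag{1.2}$$
3. If $S$ is analytic, then (a), (b) and (c) are equivalent.

Conditions (c) and (d) hold automatically for bounded $B$. So, for bounded $B$, existence implies continuity in the cases 2 and 3. By Theorem 1, neither condition suffices for general semigroups. The integral in (c) is the classical one for real Gaussian processes [12].

## 2. Preliminaries

Throughout,
$$\varphi(t)=\|\Phi(t)\|_2^2,\qquad q(t)=\operatorname{Tr}Q_t=\int_0^t\varphi,\qquad h_m=2^{-2^m}\quad(m\ge0).$$
Note that $h_{m+1}=h_m^2\le h_m/2$. We exclude the trivial case $q(1)=0$.

### Reductions

It suffices to prove continuity on $[0,1]$, because $X(n+\cdot)-S(\cdot)X(n)$ has the law of $X$.

For $\omega\ge0$, let $\tilde X$ be the process with semigroup $e^{-\omega t}S(t)$ and kernel $e^{-\omega t}\Phi(t)$. This kernel inherits each of our hypotheses on $Q_t$ and $\varphi$. The stochastic Fubini theorem gives
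$$X(t)=\tilde X(t)+\omega\int_0^tS(t-s)\tilde X(s)\,ds .$$
When proving continuity we may therefore assume
$$M:=\sup_{t\ge0}\|S(t)\|<\infty .$$
In Theorem 3(2) we may assume $M=1$, since (a) and (d) are invariant under equivalent Hilbert renorming.

Let $X^\varepsilon=(I-S(\varepsilon))X$. It has the kernel $(I-S(\varepsilon))\Phi$, and we mark the associated quantities with a superscript $\varepsilon$. The process
$$S(\varepsilon)X(t)=\int_0^tS(t-s)\Phi(\varepsilon)\,dW(s)$$
is continuous by (1.1). If $\mathbb E\|X^\varepsilon\|_\infty\to0$, these processes are Cauchy in $L^1(\Omega;C([0,1];H))$, and their limit is a modification of $X$. Hence
$$\mathbb E\|X^\varepsilon\|_\infty\to0\ \text{ as }\varepsilon\downarrow0\quad\Longrightarrow\quad X\text{ is continuous}. \tag{2.1}$$
We will combine this with dominated convergence, using, for each $t>0$,
$$\varphi^\varepsilon(t)\le(1+M)^2\varphi(t),\quad \|Q_t^\varepsilon\|\le(1+M)^2\|Q_t\|,\quad \varphi^\varepsilon(t)\to0,\quad \|Q^\varepsilon_t\|\le q^\varepsilon(t)\to0. \tag{2.2}$$

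### Upper bounds

By Jensen's inequality, if real random variables $\eta_1,\dots,\eta_N$ satisfy $\mathbb Ee^{\beta\eta_i}\le K$ with $\beta>0$, then
$$\mathbb E\max_i\eta_i\le\beta^{-1}\log(KN). \tag{2.3}$$

If $\xi\sim\mathcal N(0,R)$ in $H$ and $4\beta\|R\|\le1$, then
$$\mathbb E e^{\beta|x+\xi|^2}\le\exp\big(\beta\langle(I-2\beta R)^{-1}x,x\rangle+2\beta\operatorname{Tr}R\big). \tag{2.4}$$
To see this, diagonalize $R$, compute the one-dimensional integrals, and use $(1-z)^{-1/2}\le e^z$ for $0\le z\le\frac12$.

Let $Z_1,\dots,Z_N$ be continuous centred Gaussian martingales whose terminal covariances have trace at most $v$ and norm at most $\sigma^2$. Then
$$\mathbb E\max_i\sup_s|Z_i(s)|^2\le2v+4\sigma^2\log(4N). \tag{2.5}$$
Indeed, take $\beta=1/(4\sigma^2)$. Doob's $L^2$ inequality for the submartingale $e^{\beta|Z_i|^2/2}$ and (2.4) give $\mathbb E\sup_se^{\beta|Z_i(s)|^2}\le4e^{2\beta v}$. Now apply (2.3).

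### A lower bound

**Lemma 4.** Let $\xi$ be a centred, mean-square continuous, real Gaussian process on a nondegenerate compact interval $T$. Put $\rho(s,t)=\|\xi_s-\xi_t\|_{L^2}$. Suppose that numbers $\delta_m\ge0$ satisfy
$$\operatorname{Leb}\{t\in T:\rho(s,t)<\delta_m\}\le\tfrac12h_m\operatorname{Leb}(T)\qquad(s\in T,\ m\ge0).$$
Then $\sum_m2^{m/2}\delta_m\le C\,\mathbb E\sup_{T\cap\mathbb Q}|\xi|$, with $C$ absolute. If the series diverges, the supremum is almost surely infinite.

*Proof.* The supremum of the absolute values of a countable centred Gaussian family is either integrable or almost surely infinite [3]. In the first case, Talagrand's majorizing measure theorem [15] provides sets $T_m\subset T$ with at most $2^{2^m}=1/h_m$ points such that
$$\sum_m2^{m/2}\rho(t,T_m)\le C\,\mathbb E\sup_{T\cap\mathbb Q}|\xi|\qquad(t\in T).$$
By hypothesis, $\rho(t,T_m)\ge\delta_m$ on at least half of $T$. Average over $t$. ∎

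## 3. The counterexample: proof of Theorem 1

We use finite-dimensional blocks with widely separated decay rates. Each block rotates at many frequencies, so that at exceptional times a fixed fraction of its norm lies in one distinguished direction. The distinguished directions form a conditional basis, which lets these contributions add up. Multipliers on conditional bases are a classical source of counterexamples [2] and are also used in [16].

Fix $0<\eta<(1-\alpha)/2$.

**Step 1: a conditional basis.** Let $E$ be the closed span of the functions $\cos j\theta$, $j\ge1$, in the real space $L^2((-\pi,\pi),|\theta|^{\eta-1}d\theta)$. Let $e_j$ be $\cos j\theta$ normalized to have norm one.

Babenko's theorem [1] says that the Fourier partial sum operators are uniformly bounded on $L^2(|\theta|^a d\theta)$ for $-1<a<1$. Hence $(e_j)$ is a Schauder basis of $E$. Let $b\ge1$ be its basis constant.

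Let $y$ be the orthogonal projection of the constant function $1$ onto $E$. We have
$$\langle y,\cos j\theta\rangle=2j^{-\eta}\int_0^{j\pi}v^{\eta-1}\cos v\,dv,$$
and the integral tends to $\Gamma(\eta)\cos(\pi\eta/2)>0$. The norms of $\cos j\theta$ are bounded. So, for some $c>0$,
$$y_j:=\langle y,e_j\rangle\ge cj^{-\eta}\quad\text{for all large }j. \tag{3.1}$$

**Step 2: the semigroup.** For $j\ge1$ put
$$\lambda_j=N_{2j+1},\qquad n_j=\lceil j^{2\eta-2}\lambda_j\rceil\le\lambda_j .$$
Regard $K_j=\mathbb C^{n_j}$ as a real Hilbert space, and define
$$A_j=\operatorname{diag}(-\lambda_j+2\pi i\,3^k)_{k=1}^{n_j},\qquad u_j=n_j^{-1/2}(1,\dots,1).$$
Then $e^{tA_j}$ is $e^{-\lambda_jt}$ times an orthogonal map. Since $\lambda_1=16$ and $\lambda_{j+1}=2^{2^{\lambda_j}}$,
$$\|A_j\|\le\lambda_{j+1},\qquad\lambda_{j+1}\ge2\lambda_j,\qquad n_{j+1}\ge2n_j .$$

Form the orthogonal sum
$$H=E\oplus\bigoplus_{j\ge1}(K_j\ominus\mathbb Ru_j).$$
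Let $J_j:K_j\to H$ be the isometry that sends $u_j$ to $e_j$ and is the inclusion on $K_j\ominus\mathbb Ru_j$. Every $x\in H$ has a unique expansion $x=\sum_jJ_j\pi_jx$ with $\pi_jx\in K_j$. The partial sum projections have norm at most $b$, so $\|\pi_j\|\le2b$.

Set $S(0)=I$ and
$$S(t)=\sum_jJ_je^{tA_j}\pi_j\qquad(t>0).$$
The series converges in Hilbert–Schmidt norm, and $S$ is a semigroup.

Fix $t>0$ and let $n$ be the number of indices with $\lambda_jt\le1$. For $j<n$ we use $\|e^{tA_j}-I\|\le t\|A_j\|\le t\lambda_{j+1}$. This gives
$$\|S(t)\|\le b+2b\Big(\sum_{j<n}t\lambda_{j+1}+1+\sum_{j>n}e^{-\lambda_jt}\Big)\le b+2b(2+1+1)=9b .$$
The semigroup is strongly continuous on the dense span of the spaces $J_jK_j$, hence on $H$.

**Step 3: integrability.** Since $n_j$ grows at least geometrically,
$$\|S(t)\|_2^2\le C\Big(\sum_j\sqrt{n_j}\,e^{-\lambda_jt}\Big)^2\le C'\sum_{i\le j}\sqrt{n_in_j}\,e^{-\lambda_jt}\le C''\sum_jn_je^{-\lambda_jt}.$$
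For $t\ge\lambda_j^{-2}$ we have $\log^*(1/t)\le2j+2$. For smaller $t$ we use $\log^*(1/t)\le Ct^{-1/2}$. Hence
$$\int_0^1(\log^*\tfrac1t)^\alpha e^{-\lambda_jt}dt\le Cj^\alpha/\lambda_j.$$
Because $\alpha+2\eta<1$, it follows that
$$\int_0^1\|S(t)\|_2^2(\log^*\tfrac1t)^\alpha dt\le C\sum_jj^\alpha\big(j^{2\eta-2}+\lambda_j^{-1}\big)<\infty .$$

**Step 4: unboundedness.** Let $T\subset(0,\infty)$ be a nondegenerate compact interval of length at most one, with left endpoint $a$. We apply Lemma 4 to $\xi_t=\langle X(t),y\rangle$.

For $s<t$ in $T$ and $v=t-s$, the Itô isometry gives
$$\rho(s,t)^2\ge\int_0^a|(S(r+v)-S(r))^*y|^2\,dr .$$
The operator $J_j^*$ is a contraction. Also $S(r)J_j=J_je^{rA_j}$ and $J_j^*y=y_ju_j$, so $J_j^*S(r)^*y=y_je^{rA_j^*}u_j$. For all large $j$, therefore,
$$\rho(s,t)^2\ge y_j^2\,|e^{vA_j^*}u_j-u_j|^2\int_0^ae^{-2\lambda_jr}dr\ge\frac{y_j^2}{4\lambda_j}\,|e^{vA_j^*}u_j-u_j|^2 .$$
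Taking the inner product with $u_j$ gives
$$|e^{vA_j^*}u_j-u_j|\ge1-e^{-\lambda_jv}f_j(v),\qquad f_j(v)=\frac1{n_j}\sum_{k=1}^{n_j}\cos(2\pi3^kv).$$
The function $f_j$ is even. So for all $s,t\in T$ and all large $j$,
$$\rho(s,t)<\frac{y_j}{4\sqrt{\lambda_j}}\quad\Longrightarrow\quad f_j(t-s)>\tfrac12. \tag{3.2}$$

We estimate the exceptional set by a Riesz product. For $|z|\le1$, convexity gives $e^{z/2}\le\cosh\frac12+z\sinh\frac12$. Every nonempty product of distinct functions $\cos(2\pi3^kv)$ has integral zero over $[0,1]$. Hence
$$\int_0^1e^{n_jf_j(v)/2}dv\le(\cosh\tfrac12)^{n_j}\le e^{n_j/8}.$$
By Markov's inequality and periodicity, $\{f_j>\frac12\}$ has measure at most $e^{-n_j/8}$ in any interval of length one.

Choose the integer $m_j$ with $n_j/16<2^{m_j}\le n_j/8$. These integers are distinct, and $h_{m_j}\ge2^{-n_j/8}$. For large $j$ it follows that $e^{-n_j/8}\le\frac12h_{m_j}\operatorname{Leb}(T)$.

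By (3.2), Lemma 4 applies with $\delta_{m_j}=y_j/(4\sqrt{\lambda_j})$ for $j\ge j_0$, and $\delta_m=0$ for all other $m$. By (3.1),
$$\sum_m2^{m/2}\delta_m\ge\frac1{16}\sum_{j\ge j_0}y_j\sqrt{n_j/\lambda_j}\ge\frac c{16}\sum_{j\ge j_0}j^{-\eta}j^{\eta-1}=\infty .$$
Thus $\xi$ is almost surely unbounded on $T\cap\mathbb Q$. Letting $T$ run through the intervals with rational endpoints proves Theorem 1. ∎

## 4. Necessary conditions: proof of Theorem 3(1)

The implication (a)⇒(b) is clear. For $F\subset\mathbb N_0$ put
$$p_F(y)=\sum_{m\in F}2^{m/2}|Q_{h_m}^{1/2}y|,\qquad\Lambda_F=\sup_{|y|\le1}p_F(y).$$
We omit the subscript when $F=\mathbb N_0$.

The integral of $1/(t\sqrt{\log(1/t)})$ over $[h_{m+1},h_m]$ is a constant times $2^{m/2}$. Since $Q_t$ increases, (c) says that $p(y)<\infty$ for every $y$. By the uniform boundedness principle, (c) is equivalent to $\Lambda<\infty$.

**(b)⇒(c).** For $\xi=\langle X,y\rangle$, the noise between times $s$ and $t$ alone gives $\rho(s,t)\ge|Q_{|t-s|}^{1/2}y|$. As $2h_{m+2}\le h_m/2$, Lemma 4 applies on $[0,1]$ with $\delta_m=|Q_{h_{m+2}}^{1/2}y|$. The first two terms of $p(y)$ are at most $C\,\mathbb E|\xi_1|$. Hence
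$$p(y)\le C\,\mathbb E\|\langle X,y\rangle\|_\infty. \tag{4.1}$$
Under (b), the right side is finite by Gaussian integrability.

**(c)⇒(d).** We claim that for disjoint sets $F_k$,
$$\sum_k\Lambda_{F_k}^2\le\Lambda^2. \tag{4.2}$$
Take finitely many unit vectors $y_k$, numbers $c_k\ge0$ with $\sum c_k^2=1$, and independent random signs $\epsilon_k$. Put $y=\sum\epsilon_kc_ky_k$. Then $\mathbb E|y|\le1$, and Jensen's inequality gives $\mathbb Ep_{F_k}(y)\ge c_kp_{F_k}(y_k)$. Therefore
$$\sum_k c_kp_{F_k}(y_k)\le\mathbb Ep(y)\le\Lambda.$$
Optimizing over $y_k$ and $c_k$ proves (4.2).

Applying (4.2) to singletons, we obtain
$$\int_0^1\|Q_t\|\frac{dt}t\le\|Q_1\|+\sum_m2^m\|Q_{h_m}\|\le q(1)+\Lambda^2 .$$
This proves (d). Together with (4.1) and $q(1)=\mathbb E|X(1)|^2$, it also proves the lower bound in (1.2). ∎

## 5. Contraction semigroups: proof of Theorem 3(2)

Assume $\|S(t)\|\le1$. Then $\varphi$ is nonincreasing, so $\varphi(t)\le q(1)/t$ for $t\le1$. Put
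$$D(u)=(I-S(u)^*S(u))^{1/2},\qquad\text{so that}\quad|D(u)x|^2=|x|^2-|S(u)x|^2 .$$
We decompose $|X(t)|^2$ according to when the semigroup would dissipate it if the noise stopped at time $t$.

For $t\in[0,1]$ let $r_m=(\lfloor t/h_m\rfloor+2)h_m$. Then $h_m<r_m-t\le2h_m$, so $r_m$ decreases to $t$. Telescoping gives
$$|X(t)|^2=|S(r_0-t)X(t)|^2+\sum_{m\ge0}\big|D(r_m-r_{m+1})\,S(r_{m+1}-t)X(t)\big|^2. \tag{5.1}$$

For fixed $r$, the process $S(r-t)X(t)=\int_0^t\Phi(r-s)\,dW(s)$ is a martingale in $t\le r$. Since $r_0\in\{1,\frac32,2\}$, Doob's inequality bounds the expected supremum of the first term in (5.1) by $12q(2)\le24q(1)$.

Fix $m$. As $t$ varies, the pair $(r,u)=(r_{m+1},r_m-r_{m+1})$ takes at most $2/h_{m+1}$ values. Each satisfies $h_{m+1}+u\le2h_m$. The $m$-th summand in (5.1) equals $|Z_{r,u}(t)|^2$, where
$$Z_{r,u}(t)=\int_0^tD(u)\Phi(r-s)\,dW(s),\qquad0\le t\le r-h_{m+1}.$$
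This Gaussian martingale has terminal covariance
$$R=\int_{h_{m+1}}^rD(u)\Phi(s)\Phi(s)^*D(u)\,ds.$$

Since $\|D(u)\Phi(s)\|_2^2=\varphi(s)-\varphi(s+u)$, for every $v>0$ we have
$$\int_v^\infty\|D(u)\Phi(s)\|_2^2\,ds\le\int_v^{v+u}\varphi(s)\,ds. \tag{5.2}$$
Taking $v=h_{m+1}$ gives
$$\operatorname{Tr}R\le q(2h_m)-q(h_{m+1})\le q(2h_m)-q(2h_{m+2}).$$
To bound $\|R\|$, split its defining integral at $v=\sqrt{h_m}$. The part with $s\le v$ is dominated by $D(u)Q_vD(u)$. By (5.2), the rest has trace at most $2h_m\varphi(v)$. Thus
$$\|R\|\le\|Q_{\sqrt{h_m}}\|+2\sqrt{h_m}\,q(1).$$

By (2.5), the expected supremum of the $m$-th summand is at most
$$2\big(q(2h_m)-q(2h_{m+2})\big)+C2^m\big(\|Q_{\sqrt{h_m}}\|+\sqrt{h_m}\,q(1)\big).$$
Now sum over $m$. The first terms telescope, and $\sum2^m\sqrt{h_m}<\infty$. The intervals $[h_m^{1/2},h_m^{1/4})$ are disjoint and have $dt/t$-measure $2^{m-2}\log2$. We obtain
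$$\mathbb E\|X\|_\infty^2\le C\Big(q(1)+\int_0^1\|Q_t\|\frac{dt}t\Big).$$
This completes (1.2). If (d) holds, apply this estimate to $X^\varepsilon$. Continuity follows from (2.2) and (2.1). ∎

**Remark (multiplicative noise).** The upper bound and the continuity statement also hold for $\int_0^t\Phi(t-s)G(s)\,dW(s)$, where $G$ is a strongly predictable process of operators on $U$ with $\|G\|\le1$.

Indeed, the terminal value $Z$ of each martingale above then satisfies $\mathbb Ee^{\langle Z,y\rangle}\le e^{\langle Ry,y\rangle/2}$, with the same deterministic $R$. Substitute $y=\sqrt{2\beta}\,\zeta$, with $\zeta$ standard Gaussian in a finite-dimensional subspace, integrate, and let the subspace increase. This gives (2.4) with $x=0$, which is all that (2.5) needs. The approximants in (2.1) are continuous by factorization for bounded Hilbert–Schmidt integrands [6, Chapter 7].

## 6. A decomposition by the age of the noise

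The two remaining proofs use the same decomposition. Let $1=g_0>g_1>\cdots$ be integer powers of two. For $t\in[0,1]$ define
$$t_j=g_j^4\lfloor t/g_j^4\rfloor,\qquad s_j=\max(t_j-g_j,0),\qquad\xi_j(t)=\int_{s_{j-1}}^{s_j}\Phi(t_j-r)\,dW(r).$$
Since $0=s_0\le s_1\le\cdots$ and $s_j\to t$,
$$X(t)=\sum_{j\ge1}S(t-t_j)\xi_j(t)\quad\text{in }L^2(\Omega;H). \tag{6.1}$$

Put $\bar g_j=\min(1,2g_{j-1})$. The following facts are immediate from the definitions.

* For fixed $t$, the vectors $\xi_j(t)$, $j\ge1$, are independent.
* The numbers $t_0,\dots,t_j$ and the vectors $\xi_1(t),\dots,\xi_j(t)$ depend on $t$ only through $t_j$. The latter takes at most $2g_j^{-4}$ values.
* In the integral defining $\xi_j(t)$, the argument of $\Phi$ lies in $[g_j,\bar g_j]$.

The last fact implies
$$\operatorname{Cov}\xi_j(t)\le R_j:=Q_{\bar g_j},\qquad\mathbb E|\xi_j(t)|^2\le a_j^2:=q(\bar g_j)-q(g_j). \tag{6.2}$$
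Each point lies in at most two of the intervals $(g_j,\bar g_j)$. In particular, $\sum a_j^2\le2q(1)$.

## 7. Analytic semigroups: proof of Theorem 3(3)

Assume (c), so that $\Lambda<\infty$. Take $g_j=h_j$ for $j\ge1$. Since $\bar g_j\le h_{j-2}$ for $j\ge2$,
$$\sum_j2^{j/2}|R_j^{1/2}y|\le L|y|,\qquad L:=\sqrt{2q(1)}+2\Lambda. \tag{7.1}$$

**Step 1: removing the semigroup from (6.1).** We can write $\xi_j(t)=S(g_j/2)\xi_j'(t)$, where $\xi'_j(t)$ depends on $t$ only through $t_j$ and $\mathbb E|\xi_j'(t)|^2\le q(1)$. Analyticity gives $\|AS(r)\|\le C/r$ for $0<r\le1$. Hence $\|(S(t-t_j)-I)S(g_j/2)\|\le Cg_j^3$. Bounding a maximum by a sum over the values of $t_j$, we get
$$\mathbb E\sup_t|(S(t-t_j)-I)\xi_j(t)|^2\le Cg_j^2\,q(1). \tag{7.2}$$
These errors are summable in $L^2$. It remains to estimate $Y_n(t)=\sum_{j\le n}\xi_j(t)$ uniformly in $n$.

**Step 2: choice of weights.** Fix $n$. We claim that there are $\beta_1,\dots,\beta_n>0$ with
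$$\sum_{j\le n}\beta_jR_j\le\tfrac18I,\qquad\sum_{j\le n}2^j/\beta_j\le128L^2. \tag{7.3}$$
The argument is of Grothendieck–Maurey factorization type.

Let $\Theta\ge0$ have trace one, and let $\zeta\sim\mathcal N(0,\Theta)$. Every centred Gaussian vector $Z$ satisfies $\mathbb E|Z|^4\le3(\mathbb E|Z|^2)^2$. By Hölder's inequality, $(\mathbb E|Z|^2)^{1/2}\le\sqrt3\,\mathbb E|Z|$. So (7.1) gives
$$\inf_{b\in(0,\infty)^n}\sum_{j\le n}\Big(\frac{2^j}{b_j}+b_j\operatorname{Tr}(R_j\Theta)\Big)=2\sum_{j\le n}2^{j/2}\big(\mathbb E|R_j^{1/2}\zeta|^2\big)^{1/2}\le2\sqrt3L .$$
The expression being minimized is convex in $b$ and affine in the vector $(\operatorname{Tr}R_j\Theta)_{j\le n}$. The closure of the set of these vectors is compact and convex in $\mathbb R^n$. By the minimax theorem, some $b$ satisfies
$$\sum_{j\le n}2^j/b_j+\Big\|\sum_{j\le n}b_jR_j\Big\|\le4L.$$
Take $\beta_j=b_j/(32L)$.

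**Step 3: the maximal inequality.** Put
$$G_j=I-2\sum_{j<i\le n}\beta_iR_i\ge\tfrac34I,\qquad V_j(x)=\langle G_j^{-1}x,x\rangle .$$
Let $R=\operatorname{Cov}\xi_j(t)$. By (7.3), we may apply (2.4) to $G_j^{-1/2}(x+\xi_j(t))$ with $\beta=\beta_j$. Since $G_j-2\beta_jR\ge G_{j-1}$, the result is
$$\mathbb E\exp\big(\beta_jV_j(x+\xi_j(t))\big)\le\exp\big(\beta_jV_{j-1}(x)+3\beta_ja_j^2\big).$$
The vector $\xi_j(t)$ is independent of $Y_{j-1}(t)$. Thus (2.3) yields
$$\mathbb E\max_t\big[V_j(Y_j(t))-V_{j-1}(Y_{j-1}(t))\big]\le3a_j^2+\beta_j^{-1}\log(2g_j^{-4})\le3a_j^2+4\cdot2^j/\beta_j .$$
Sum over $j$, using $V_n(x)=|x|^2$ and $Y_0=0$. We get
$$\mathbb E\max_t|Y_n(t)|^2\le6q(1)+512L^2.$$
Combine this with (7.2), and pass to the limit in (6.1), first on finite sets of times. This gives
$$\mathbb E\|X\|_\infty^2\le C_S\big(q(1)+\Lambda^2\big), \tag{7.4}$$
where $C_S$ depends only on the semigroup.

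**Step 4: continuity.** We have $\Lambda_{[n,\infty)}\to0$. Otherwise there would be infinitely many disjoint finite sets $F_k$ with $\inf_k\Lambda_{F_k}>0$, contradicting (4.2).

Since $Q_t^\varepsilon=(I-S(\varepsilon))Q_t(I-S(\varepsilon))^*$,
$$\Lambda^\varepsilon\le q^\varepsilon(1)^{1/2}\sum_{m<n}2^{m/2}+(1+M)\Lambda_{[n,\infty)} .$$
Hence $\Lambda^\varepsilon\to0$. Apply (7.4) to $X^\varepsilon$ and use (2.1). ∎

## 8. General semigroups: proof of Theorem 2

Put $|x|_S=\sup_{u\ge0}|S(u)x|$. Then $|x|\le|x|_S\le M|x|$, and $S$ is contractive in this norm. It need not be a Hilbert norm, so Section 5 does not apply.

### 8.1. A martingale inequality

Let $\Gamma_n$ be the least constant such that
$$\mathbb E\Big|\sum_{i=1}^nS(\tau_n-\tau_i)d_i\Big|_S^2\le\Gamma_n\sum_{i=1}^n\mathbb E|d_i|^2 \tag{8.1}$$
for all of the following data:

* a filtration $(\mathcal G_i)_{i=0}^n$ on any probability space;
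* square integrable $H$-valued martingale differences $d_1,\dots,d_n$;
* finite random times $\tau_1\le\dots\le\tau_n$, with $\tau_i$ measurable with respect to $\mathcal G_{i-1}$.

The triangle inequality gives $\Gamma_n\le M^2n$. We improve the exponent by a doubling argument, in the spirit of the theory of martingale type [14].

**Lemma 5.** There are $\alpha_0\in(0,1)$ and $C$, depending only on $M$, such that $\Gamma_n\le Cn^{\alpha_0}$ whenever $n$ is a power of two.

*Proof.* With $\kappa=34M^2$, we show that
$$\Gamma_{2n}\le\frac\kappa{\kappa+1}(2\Gamma_n+1). \tag{8.2}$$
If $2^{\alpha_0}=2\kappa/(\kappa+1)$, this gives $\Gamma_{2n}+2\le2^{\alpha_0}(\Gamma_n+2)$, and the lemma follows.

Consider data of length $2n$. Put $v_1=\sum_{i\le n}\mathbb E|d_i|^2$ and $v_2=\sum_{i>n}\mathbb E|d_i|^2$, and normalize so that $v_1+v_2=1$. Let $\tau\ge\tau_{2n}$ be any finite $\mathcal G_{2n}$-measurable time. Set
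$$z=\sum_{i\le n}S(\tau_n-\tau_i)d_i,\qquad a=S(\tau-\tau_n)z,\qquad b=\sum_{i>n}S(\tau-\tau_i)d_i .$$
The left side of (8.1), for length $2n$, equals $\sup_\tau\mathbb E|a+b|^2$. To see this, choose $\tau-\tau_{2n}$ optimally among the first $k$ nonnegative rationals and let $k\to\infty$.

We have $\mathbb E|a|^2\le\mathbb E|z|_S^2\le\Gamma_nv_1$ and $\mathbb E|b|^2\le\Gamma_nv_2$. By the parallelogram law,
$$\Delta:=2\Gamma_n-\mathbb E|a+b|^2=2(\Gamma_nv_1-\mathbb E|a|^2)+2(\Gamma_nv_2-\mathbb E|b|^2)+\mathbb E|a-b|^2. \tag{8.3}$$
All three terms on the right are nonnegative.

Enlarge the probability space by an independent uniform variable $\vartheta$. Let $\tau'$ be the $\vartheta$-quantile of the conditional law of $\tau$ given $\mathcal G_n$. Given $\mathcal G_n$, the times $\tau$ and $\tau'$ are independent and identically distributed. Put $a'=S(\tau'-\tau_n)z$. Then $\mathbb E|a'|^2=\mathbb E|a|^2$. Since $\mathbb P(\tau'<\tau\mid\mathcal G_n)\le\frac12$,
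$$\mathbb E\big[|a'|^2\mathbf 1_{\tau'<\tau}\big]\le\tfrac12\mathbb E|z|_S^2\le\tfrac12\Gamma_nv_1 .$$
On the event $\{\tau'\ge\tau\}$ we have
$$a'=S(\tau'-\tau)(a-b)+\sum_{i>n}\mathbf 1_{\tau_i\le\tau'}\,S(\tau'-\tau_i)d_i .$$
The time $\tau'$ is $\mathcal G_n\vee\sigma(\vartheta)$-measurable. So the terms of the last sum are martingale differences for the filtration $\mathcal G_i\vee\sigma(\vartheta)$. The sum therefore has second moment at most $M^2$. Adding the contributions of the two events gives
$$\mathbb E|a|^2\le\tfrac12\Gamma_nv_1+2M^2\mathbb E|a-b|^2+2M^2 .$$
Multiply by two, rearrange, and use (8.3):
$$\mathbb E|a|^2\le(\Gamma_nv_1-\mathbb E|a|^2)+4M^2\mathbb E|a-b|^2+4M^2\le4M^2(\Delta+1).$$
Consequently,
$$\mathbb E|a+b|^2\le8\,\mathbb E|a|^2+2\,\mathbb E|a-b|^2\le\kappa(\Delta+1).$$
Substituting the definition of $\Delta$ and taking the supremum over $\tau$ proves (8.2). ∎

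### 8.2. Proof of Theorem 2

Fix $\alpha\in(\alpha_0,1)$ and an integer $\nu\ge2/\gamma$. Use Section 6 with $g_j=N_j^{-\nu}$, and put $\sigma_j^2=\|R_j\|$. Then
$$\log(2g_j^{-4})\le4\nu N_{j-1},\qquad\sigma_j=O(N_{j-1}^{-1}). \tag{8.4}$$
On $(g_j,\bar g_j)$ we have $\log^*(1/t)\ge\max(1,j-1)\ge j/2$. Hence
$$\sum_jj^\alpha a_j^2\le4\int_0^1\varphi(t)(\log^*\tfrac1t)^\alpha dt. \tag{8.5}$$

Group the terms of (6.1) into blocks $n\le j<2n$, where $n$ is a power of two. For one such block define
$$Y_{n-1}(t)=0,\qquad Y_j(t)=S(t_j-t_{j-1})Y_{j-1}(t)+\xi_j(t).$$
The block contributes $S(t-t_{2n-1})Y_{2n-1}(t)$ to $X(t)$. This has norm at most $|Y_{2n-1}(t)|_S$.

We compare the maximum over $t$ with a control problem. Define deterministic functions by backward induction:
$$V_{2n-1}(x)=|x|_S,\qquad V_{j-1}(x)=\max_t\,\mathbb E\,V_j\big(S(t_j-t_{j-1})x+\xi_j(t)\big).$$
Each maximum is over the finitely many values of $t_j$. By induction, each $V_j$ is $1$-Lipschitz for $|\cdot|_S$, hence $M$-Lipschitz for $|\cdot|$.

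Gaussian concentration [3] states that if $f$ is $M$-Lipschitz and $\xi\sim\mathcal N(0,R)$, then
$$\mathbb Ee^{\beta(f(\xi)-\mathbb Ef(\xi))}\le e^{\beta^2M^2\|R\|/2}.$$
Condition on $Y_{j-1}(t)$, which is independent of $\xi_j(t)$. By the definition of $V_{j-1}$, for all $t$ and $\beta>0$,
$$\mathbb E\exp\Big(\beta\big[V_j(Y_j(t))-V_{j-1}(Y_{j-1}(t))\big]\Big)\le e^{\beta^2M^2\sigma_j^2/2}.$$
Apply (2.3), optimize in $\beta$, and sum over $j$. This gives
$$\mathbb E\max_t|Y_{2n-1}(t)|_S\le V_{n-1}(0)+M\sum_{j=n}^{2n-1}\sigma_j\sqrt{8\nu N_{j-1}}. \tag{8.6}$$

To bound $V_{n-1}(0)$, construct the optimally controlled chain, starting from $x_{n-1}=0$. At step $j$, choose the smallest value of $t_j$ that attains the maximum defining $V_{j-1}(x_{j-1})$. For this choice put $w_j=t_j-t_{j-1}$. Conditionally on the past, sample $d_j$ with the law of the corresponding $\xi_j(t)$. Set
$$x_j=S(w_j)x_{j-1}+d_j.$$

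By construction, $V_{n-1}(0)=\mathbb E|x_{2n-1}|_S$. The $d_j$ are martingale differences with $\mathbb E|d_j|^2\le a_j^2$. The times $\tau_j=w_n+\dots+w_j$ are predictable and nondecreasing, and
$$x_{2n-1}=\sum_{j=n}^{2n-1}S(\tau_{2n-1}-\tau_j)d_j .$$
Lemma 5 therefore gives
$$V_{n-1}(0)\le C\Big(n^{\alpha_0}\sum_{j=n}^{2n-1}a_j^2\Big)^{1/2}\le Cn^{(\alpha_0-\alpha)/2}\Big(\sum_jj^\alpha a_j^2\Big)^{1/2}.$$

Sum (8.6) over $n=1,2,4,\dots$ and use (8.5). We obtain
$$\mathbb E\|X\|_\infty\le C\Big(\int_0^1\varphi(t)(\log^*\tfrac1t)^\alpha dt\Big)^{1/2}+C\sum_{j\ge1}\sigma_j\sqrt{N_{j-1}}, \tag{8.7}$$
where $C$ depends only on $M$, $\alpha$ and $\nu$. The series converges by (8.4).

Finally, apply (8.7) to $X^\varepsilon$. By (2.2) and dominated convergence, both terms tend to zero. By (2.1), $X$ is continuous. ∎
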